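\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Algebras of constant rank]{Algebras of constant rank, quasicomposition algebras, and radial minimal cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
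A real algebra has constant rank if the ranks of left and of right multiplication by a nonzero element do not depend on the element. The main result is that the rank $r$ of such an algebra of dimension $n$ is at most the Hurwitz--Radon number $\rho(n)$, with exactly three exceptions: $(n,r)=(3,2)$, $(6,4)$, $(7,6)$. A metrized algebra of constant rank has dimension $1,2,3,4,6,7$ or $8$. This extends the theorems of Bott--Milnor--Kervaire and Adams to algebras with zero divisors. The quasicomposition algebras, introduced by Fox and Tkachev to construct cubic minimal cones, are then classified over every field of characteristic not $2$: up to isotopy and extension of scalars there are seven. Finally, every harmonic solution of degree at least four of Hsiang's radial equation for minimal cones is shown to be a multiple of a Cartan--M\"unzner polynomial.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
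\tableofcontents

\section{Introduction}

The Hurwitz algebras and the cross products underlie many of the known algebraic minimal cones. This paper explains why the supply of such algebras ends in dimension eight, and why the cones built from them are peculiar to degree three.

Hsiang \cite{Hsiang} proposed studying the forms $u$ of degree $d$ on $\R^n$ that solve
\begin{equation}\label{radial}
|Du|^2\Delta u-\tfrac12\langle Du,D|Du|^2\rangle=-\theta|x|^{2d-4}u
\end{equation}
in the case $d=3$. The zero set of a solution is a minimal cone. The cubic solutions correspond to the commutative algebras called radial Hsiang algebras \cite[Ch.~6]{NTV}. Fox and Tkachev \cite{FT} attach to a Euclidean metrized algebra with involution a cubic form in three times as many variables. They show that it solves \eqref{radial}, suitably normalized, exactly when
\begin{equation}\label{qc}
L(x)L(x^\sigma)L(x)=h(x,x)L(x).
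\end{equation}
Algebras satisfying \eqref{qc} are called \emph{quasicomposition algebras}. In the Euclidean case $L(x)$ has the same rank for all $x\neq0$, and its corank $\delta$ is the \emph{defect}. From the structure theory of Hsiang algebras they deduce that the dimension is at most $24$ and that $\delta\in\{0,1,2,4,8\}$.

The last section of \cite{FT} leaves several questions. It asks for a classification of quasicomposition algebras, and whether they exist in dimensions $5$, $9$, $10$, $18$, as the known Hsiang algebras suggest. It proposes the study of the constant rank condition by itself, expecting a much larger class. It also asks how solutions of \eqref{radial} are related to isoparametric hypersurfaces. The results obtained here are the following.

\begin{itemize}
\item \textbf{Constant rank} (Theorems \ref{th:rank} and \ref{th:total}). No identity is assumed.
\begin{itemize}
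\item[$\diamond$] A real algebra of dimension $n$ and constant rank $r$ exists if and only if $r\le\rho(n)$ or $(n,r)\in\{(3,2),(6,4),(7,6)\}$.
\item[$\diamond$] If the algebra is metrized, its dimension and defect appear in Table \ref{tab}.
\end{itemize}
\item \textbf{Quasicomposition} (Theorem \ref{th:qc}). Over any field of characteristic not $2$, and for any metric, the dimension and defect of a quasicomposition algebra appear in Table \ref{tab}. Over the algebraic closure the algebra is isotopic to the orthogonal complement $D^\perp$ of a subalgebra $D$ of a Hurwitz algebra $C$. For Euclidean algebras this holds over $\R$.
\item \textbf{Higher degree} (Theorem \ref{th:degree}, Corollary \ref{cor:degree}). For $d\ge4$ and $n\ge3$, the nonzero harmonic solutions of \eqref{radial} are multiples of Cartan--M\"unzner polynomials, and $(d,n)$ is $(4,6)$, $(4,10)$, $(6,8)$ or $(6,14)$.
\end{itemize}

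\begin{table}[ht]
\renewcommand\arraystretch{1.25}
\begin{tabular}{l|ccccccc}
dimension $n$&$1$&$2$&$4$&$8$&$3$&$7$&$6$\\\hline
defect $\delta$&$0$&$0$&$0$&$0$&$1$&$1$&$2$\\\hline
$C$&$\R$&$\C$&$\mathbb H$&$\mathbb O$&$\mathbb H$&$\mathbb O$&$\mathbb O$\\\hline
$D$&$0$&$0$&$0$&$0$&$\R$&$\R$&$\C$
\end{tabular}
\medskip
\caption{The seven types, with their Euclidean models $D^\perp\subset C$.}\label{tab}
\end{table}

The case $r=n$ of the first result is the theorem of Bott, Milnor and Kervaire \cite{BM,Ker} on real division algebras. The case in which all multiplications have the same image is the linear form of Adams's theorem \cite{Adams,ALP}. Adams's results are used in the proof. Spaces of real matrices of constant rank have been studied through their kernel and cokernel bundles by Meshulam \cite{Mes} and by Lam and Yiu \cite{LY}, whose results for small corank already single out the cross products. The dissident maps of \cite{Die} are a special case with $\delta=1$. The new point is that constant rank on \emph{both} sides partitions the algebra into linear subspaces, and this bounds the defect by $8$ unless all multiplications have the same image. The size of these subspaces is estimated as in Ferus's bound for totally geodesic foliations \cite{Ferus}. The use of spin representations to restrict bundles of low rank on projective spaces is also classical; see \cite{AdamsGD}.

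The second result contains the classification of cross products \cite{BG} and characterizes the six-dimensional vector color algebra of \cite{EM}. Its proof rests on a step that doubles the defect, and uses neither topology nor Hsiang algebras.

Cui \cite{Cui} proved that a harmonic solution of \eqref{radial} is of Cartan--M\"unzner type if its zero set is nonsingular away from the origin. That hypothesis fails for most cubic solutions, and it is removed here for $d\ge4$. The proof uses the analogue of the conserved energy found for cubics in \cite{FT2}, together with an inequality of Schur. Inequalities of this kind have been applied to $p$-harmonic polynomials in \cite{MS}.

Section \ref{sec:metr} fixes terminology and gives the examples. Section \ref{sec:rank} treats algebras of constant rank. Section \ref{sec:qc} classifies quasicomposition algebras, and Section \ref{sec:triples} lists the minimal cones they yield. Section \ref{sec:degree} treats higher degree.

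\section{Metrized algebras and trilinear forms}\label{sec:metr}

\subsection{Definitions}
Throughout, $\F$ is a field of characteristic not $2$. An algebra $(\A,\diamond)$ is finite-dimensional and has nonzero product. It need not be associative or unital. Its left and right multiplications are $L(x)$ and $R(x)$. A \emph{metric} is a nondegenerate symmetric bilinear form $h$, and $q(x)=h(x,x)$. A vector is \emph{anisotropic} if $q(x)\ne0$, and a \emph{unit vector} if $q(x)=1$.

As in \cite{FT}, an algebra is \emph{metrized} if it carries a metric $h$ and an isometric antiautomorphism $\sigma$, with $\sigma^2=1$, such that $h(x\diamond y,z)=h(x,z\diamond y^\sigma)$. Then $L(x)^*=L(x^\sigma)$, and
\begin{equation}\label{tdef}
t(x,y,z)=h(x\diamond y,z^\sigma)
\end{equation}
is invariant under cyclic permutations. A \emph{quasicomposition algebra} is a metrized algebra satisfying \eqref{qc}. That identity is homogeneous of degree $3\le|\F|$, so it survives extension of scalars.

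Two metrized algebras are \emph{isotopic} if there are linear isometries $\alpha,\beta,\gamma$ with $\gamma(x\diamond y)=\alpha x\diamond'\beta y$. Equivalently, their forms \eqref{tdef} correspond under three independent isometries of the arguments.

\subsection{Examples}
A \emph{Hurwitz algebra} is a unital algebra with a metric satisfying $q(xy)=q(x)q(y)$. Its dimension is $1$, $2$, $4$ or $8$. It is determined by its dimension if $\F$ is algebraically closed, or if $\F=\R$ and $h$ is positive definite \cite{SV}.

\begin{example}\label{ex:CD}
Let $C$ be a Hurwitz algebra. Let $D$ be zero or a Hurwitz subalgebra with $2\dim D<\dim C$. Give $D^\perp$ the product obtained by orthogonal projection, and let $\sigma$ be conjugation. This is a metrized algebra.

For anisotropic $x\in D^\perp$, left multiplication by $x$ in $C$ is $\sqrt{q(x)}$ times an isometry. It maps $xD\subset D^\perp$ onto $D$ and, when $D\ne0$, preserves $(D\oplus xD)^\perp$. Hence \eqref{qc} holds in $D^\perp$, and $\ker L(x)=xD$.

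This gives the seven columns of Table \ref{tab}. The last three are the cross products on $\R^3$ and $\R^7$ and the conjugated cross product on $\C^3$.
\end{example}

\section{Algebras of constant rank}\label{sec:rank}

\subsection{Statements}
In this section $\F=\R$ and $n=\dim\A$. The Hurwitz--Radon function is $\rho(2^{4a+b}\cdot\mathrm{odd})=8a+2^b$, where $0\le b\le3$.

\begin{definition}
The algebra $\A$ has \emph{constant rank} if the rank of $L(x)$ is the same for all $x\neq0$, and so is the rank of $R(x)$. The two ranks agree by Lemma \ref{lem:image}. Their value $r$ is the \emph{rank} of $\A$, and $\delta=n-r$ is its \emph{defect}.

Such an algebra has \emph{Radon type} if $x\diamond\A=\A\diamond\A$ for all $x\ne0$. It has \emph{totally constant rank} if the bilinear forms $\zeta(x\diamond y)$, for $0\ne\zeta\in\A^*$, also all have the same rank.
\end{definition}

By the cyclic symmetry of \eqref{tdef}, a metrized algebra of any signature in which $L(x)$ has the same rank for all $x\neq 0$ has totally constant rank.

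\begin{theorem}\label{th:rank}
Let $\A$ be a real algebra of dimension $n$ and constant rank $r$.
\begin{enumerate}
\item Either $r\le\rho(n)$, or $(n,r)$ is $(3,2)$, $(6,4)$ or $(7,6)$.
\item Either $\A$ has Radon type, or $n\in\{3,4,6,7,8,16\}$.
\end{enumerate}
All the pairs allowed in \textup{(1)} and all the dimensions listed in \textup{(2)} occur.
\end{theorem}

\begin{theorem}\label{th:total}
The dimension and defect of a real algebra of totally constant rank, in particular of a metrized algebra of constant rank, appear in Table \ref{tab}.
\end{theorem}

\begin{example}\label{ex:rank}
Let $1\le r\le\rho(n)$, and let $J_1,\dots,J_r$ be Hurwitz--Radon matrices on $\R^n$. The product $x\diamond y=\sum_i\langle J_ix,y\rangle e_i$ has Radon type and rank $r$. The three exceptional pairs are realized in Example \ref{ex:CD}, by algebras not of Radon type.

For $l\in\{2,4,8\}$, let $P_0,\dots,P_l$ be the symmetric Clifford system on $\R^{2l}$ that defines the Hopf map. The vectors $P_ix$ are orthogonal and their span contains $x$. Hence
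\[
x\diamond y=(\langle x,y\rangle,\langle P_0x,y\rangle,\dots,\langle P_lx,y\rangle)\in\R^{l+2}\subset\R^{2l}
\]
has constant rank $l+1$. The image of $L(x)$ varies with $x$. This accounts for $n=4,8,16$ in Theorem \ref{th:rank}(2).
\end{example}

Let $\lambda$ be the tautological line bundle on $\R P^{n-1}$, and put $a=w_1(\lambda)$ and $\xi=\lambda-1$. Two results of Adams \cite{Adams,ALP} are needed.
\begin{itemize}
\item[(A1)] A linear space of real $N\times N$ matrices whose nonzero elements are invertible has dimension at most $\rho(N)$.
\item[(A2)] The group $\widetilde{KO}(\R P^{n-1})$ is generated by $\xi$. The group $\widetilde K(\R P^{n-1})$ is generated by the complexification of $\xi$ and has order $2^m$, where $m=\lfloor(n-1)/2\rfloor$.
\end{itemize}

\subsection{The linear fibers}
Let $\A$ have constant rank, and put $I(x)=x\diamond\A$.

\begin{lemma}\label{lem:image}
If $x,y\ne0$ and $x\diamond y=0$, then $\A\diamond y=I(x)$. In particular, the left and right ranks are equal.
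\end{lemma}

\begin{proof}
Choose $w_1,\dots,w_r$ so that the $x\diamond w_i$ form a basis of $I(x)$. Let $v\in\A$. For small $\epsilon\ne0$, the $r+1$ vectors $(x+\epsilon v)\diamond w_i$ and $v\diamond y=\epsilon^{-1}(x+\epsilon v)\diamond y$ are dependent. Letting $\epsilon\to0$ gives $v\diamond y\in I(x)$. The opposite inclusion follows by symmetry. If there are no zero divisors, both ranks are $n$.
\end{proof}

For $x\ne0$ define the linear subspace
\[
X(x)=\{v\in\A:\ v\diamond\A\subset I(x)\}.
\]
For $0\neq v\in X(x)$ one has $I(v)=I(x)$, and so $X(v)=X(x)$. Thus the subspaces $X(x)$, with the origin removed, are the fibers of the smooth map $I$ from $\A\setminus\{0\}$ to the Grassmannian. The differential $dI_x(v)\in\Hom(I(x),\A/I(x))$ sends $x\diamond w$ to $v\diamond w+I(x)$. Therefore
\begin{equation}\label{kerdI}
\ker dI_x=X(x).
\end{equation}
Let $s$ be the least dimension of the $X(x)$, and fix $X=X(x_0)$ of dimension $s$. The algebra has Radon type if and only if $s=n$.

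\begin{lemma}\label{lem:fiber}
If $\A$ does not have Radon type, then $1\le\delta\le s\le\rho(n-s)$. If moreover $s=\delta$, then $\ker L(x)$ is the same for all nonzero $x\in X$.
\end{lemma}

\begin{proof}
An algebra with $\delta=0$ has Radon type, so $\delta\ge1$. Let $0\ne x\in X$ and $0\ne y\in\ker L(x)$. By Lemma \ref{lem:image}, every nonzero $v\in\ker R(y)$ has $I(v)=\A\diamond y=I(x)$. So $\ker R(y)\subset X$ and $\delta\le s$. If $s=\delta$, then $X\diamond y=0$, which proves the last claim.

By \eqref{kerdI} and the minimality of $s$, the subspace $X(x)$ has dimension $s$ and depends smoothly on $x$ near $x_0$. Let $S_v\in\Hom(X,\A/X)$ be its derivative at $x_0$ in the direction $v$.

Suppose $S_vx=0$ with $0\ne x\in X$. Then there is a smooth curve $x_\epsilon\in X(x_0+\epsilon v)$ that starts at $x$ and has initial velocity $\dot x\in X$. Differentiating $I(x_\epsilon)=I(x_0+\epsilon v)$ and using \eqref{kerdI} gives
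\[
dI_{x_0}(v)=dI_x(\dot x)=0,
\]
so $v\in X$. Hence, if $T$ is a complement of $X$, every nonzero $x\in X$ defines an isomorphism $v\mapsto S_vx$ from $T$ to $\A/X$. Now apply (A1).
\end{proof}

\subsection{The kernel and cokernel bundles}
Assume $\delta\ge1$. On $\PP(\A)=\R P^{n-1}$ there are bundles $E$ and $F$ of rank $\delta$, with fibers $\ker L(x)$ and $\A/I(x)$. Writing $\lambda G$ for $\lambda\otimes G$, the product gives an exact sequence
\begin{equation}\label{seq}
0\to\lambda E\to\lambda\A\to\A\to F\to0,\qquad\text{so}\qquad[\lambda E]-[F]=n\xi .
\end{equation}
The bundle $F$ is trivial on $\PP(X)=\R P^{s-1}$, because $I$ is constant there.

\begin{lemma}\label{lem:wE}
The total Stiefel--Whitney class $w(E)$ is not $1$.
\end{lemma}

\begin{proof}
The manifold $Z=\{([x],[y]):x\diamond y=0\}$ is a projective bundle over each factor. Let $b$ be the pullback of $a$ from the second factor. By the Leray--Hirsch theorem $b^{n-1}\ne0$, so $b^\delta\neq0$. Over the first factor $Z=\PP(E)$, and therefore $\sum_iw_i(E)b^{\delta-i}=0$. If $w(E)=1$ this says that $b^\delta=0$.
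\end{proof}

\begin{proposition}\label{pro:SW}
Suppose that $\A$ does not have Radon type. Let $2^k$ be the least power of $2$ with $2^k\ge n$. Then $\delta\le8$, and one of the following holds.
\begin{itemize}
\item[(I)] $n=2^k$ and $w(\lambda E)=w(F)=1$.
\item[(II)] $n=2^k-\delta$, where $\delta$ is a power of $2$ with $4\delta\le2^k$, and $w(\lambda E)=w(\lambda F)=1$.
\end{itemize}
\end{proposition}

\begin{proof}
First suppose that $s=\delta$ and that $\delta$ is a power of $2$. By Lemma \ref{lem:fiber}, $E$ is trivial on $\R P^{\delta-1}$, so $w_i(E)=0$ for $0<i<\delta$. Lemma \ref{lem:wE} then gives $w(E)=1+a^\delta$, and so
\begin{equation}\label{wlE}
w(\lambda E)=(1+a)^\delta+a^\delta=1 .
\end{equation}

If $n\le2\delta$, then $n-s\le\delta\le s\le\rho(n-s)\le n-s$. Hence $s=\delta=\rho(\delta)\in\{1,2,4,8\}$ and $n=2\delta$. In this case \eqref{wlE} and \eqref{seq} give (I).

Now let $n>2\delta$, so that $\delta<2^{k-1}<n$. The element $1+a$ has order $2^k$. By (A2), a bundle of rank $\delta$ has class $(1+a)^j$ with $0\le j<2^k$. If $j\ge2^{k-1}$, this class contains $a^{2^{k-1}}\ne0$, which is impossible. So $j<n$, and the term $a^j$ forces $j\le\delta$. Thus
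\[
w(\lambda E)=(1+a)^e,\qquad w(F)=(1+a)^f,\qquad0\le e,f\le\delta .
\]
By \eqref{seq}, $e-f\equiv n\pmod{2^k}$. Both $e-f$ and $n-2^k$ have absolute value less than $2^{k-1}$. Therefore $f-e=2^k-n\ge0$.

If $f=0$, then $e=0$ and $n=2^k$. Also $s\le\rho(2^k-s)=\rho(s)$, so $\delta\le s\le8$. This is (I).

Let $f>0$. Since $F$ is trivial on $\R P^{s-1}$, one has $(1+a)^f\equiv1\pmod{a^s}$. As $f\le\delta\le s$, this forces $f=\delta=s$, and $\delta$ is a power of $2$. By \eqref{wlE}, $e=0$, so $n=2^k-\delta$. The inequality $n>2\delta$ gives $2^k\ge4\delta$. Then $\delta\le\rho(2^k-2\delta)=\rho(2\delta)$, so $\delta\le8$. Finally $w(F)=1+a^\delta$, and $w(\lambda F)=1$ as in \eqref{wlE}. This is (II).
\end{proof}

\subsection{Spin bundles of low rank}
For a real bundle $G$ on $\R P^{n-1}$, write $[G]=\operatorname{rank}G+j(G)\xi$. After complexification, $j(G)$ is defined modulo $2^m$.

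\begin{lemma}\label{lem:spin}
Let $n\ge12$, and let $G$ be a real bundle on $\R P^{n-1}$ with $w(G)=1$. Put $j=j(G)$.
\begin{enumerate}
\item If $G$ has rank at most $4$, then $2^m\mid j$.
\item If $G$ has rank at most $6$, then $2^{m-2}\mid j$.
\item If $G$ has rank at most $8$ and $m\ge7$, then $2^{m-3}\mid j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding a trivial bundle, assume that the rank is $4$, $6$ or $8$. Since $w(G)=1$, the bundle $G$ has a spin structure, and $16\mid j$.

For a complex bundle $S$ with $[S]=N+i\xi$, put $\chi(S)=N-2i$. This is defined modulo $2^{m+1}$. The ring $K(\R P^{n-1})$ is a quotient $\lambda$-ring of the representation ring of $\mathbb Z/2$, and $\chi$ is induced by the character at the generator. Hence, modulo $2^{m+1}$, the function $\chi$ is additive, multiplicative and invariant under duality, and
\[
\chi(\Lambda^2S)\equiv\tfrac12(\chi^2-N),\qquad\chi(\Lambda^3S)\equiv\tfrac16\bigl(\chi^3-(3N-2)\chi\bigr),\qquad\chi=\chi(S).
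\]

(1) Here $G_\C=S^+\otimes S^-$, where $S^\pm$ have rank $2$ and $\Lambda^2S^\pm$ is trivial. So $\chi(S^\pm)^2\equiv4\pmod{2^{m+2}}$. Each $\chi(S^\pm)$ is therefore congruent to $2$ or $-2$ modulo $2^m$. It follows that $4-2j\equiv\pm4\pmod{2^{m+1}}$. The sign is $+$ because $16\mid j$.

(2) Here $G_\C=\Lambda^2S$, where $S$ has rank $4$ and $\Lambda^3S=S^*$. With $\chi=\chi(S)$, these two relations give
\[
\chi^2-16\equiv-4j,\qquad\chi(\chi^2-16)\equiv0\pmod{2^{m+2}} .
\]
The first gives $\chi^2\equiv16\pmod{64}$, so $\chi$ is $4$ times an odd number. The second then gives $2^m\mid4j$.

(3) The half-spin bundles $S^\pm$ have rank $8$ and satisfy
\[
\Lambda^2S^\pm=\Lambda^2G_\C,\qquad S^+\otimes S^-=G_\C\oplus\Lambda^3G_\C .
\]
Put $\chi=8-2j$, so that $\chi\equiv8\pmod{32}$. The first relation gives $\chi(S^\pm)^2\equiv\chi^2\pmod{2^{m+2}}$. So each $\chi(S^\pm)/8$ is congruent to $\chi/8$ or $-\chi/8$ modulo $2^{m-5}$. Hence $\chi(S^+)\chi(S^-)\equiv\varepsilon\chi^2\pmod{2^{m+1}}$ for some $\varepsilon=\pm1$. The second relation becomes
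\[
\chi(\chi+2\varepsilon)(\chi-8\varepsilon)\equiv0\pmod{2^{m+2}} .
\]
The product $\chi(\chi+2\varepsilon)$ is $16$ times an odd number, so $2^{m-2}\mid\chi-8\varepsilon$. Since $m-2\ge5$, necessarily $\varepsilon=1$. Thus $2^{m-2}\mid2j$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{th:rank}]
Suppose that $\A$ has Radon type. For every nonzero linear form $\zeta$ on the $r$-dimensional space $\A\diamond\A$, the bilinear form $\zeta(x\diamond y)$ is nondegenerate. So $r\le\rho(n)$ by (A1).

Otherwise Proposition \ref{pro:SW} applies. Let $k\le3$. In case (I), $n\in\{2,4,8\}$ and $r\le n=\rho(n)$. In case (II), $(n,\delta)$ is $(3,1)$, $(7,1)$ or $(6,2)$. If $k=4$, case (I) holds and $\delta\ge7$, then $r\le9=\rho(16)$.

It remains to exclude all other cases with $k\ge4$. Since $j(\lambda F)=\delta-j(F)$, the relation \eqref{seq} gives, modulo $2^m$,
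\begin{equation}\label{twok}
j(\lambda E)-j(F)\equiv2^k\ \text{ in case (I)},\qquad j(\lambda E)+j(\lambda F)\equiv2^k\ \text{ in case (II)}.
\end{equation}
In each case the two bundles have rank $\delta$ and total Stiefel--Whitney class $1$. There are three possibilities.
\begin{itemize}
\item $k=4$ in case (II). Then $\delta\le4$, $n\ge12$ and $m\ge5$.
\item $k=4$ in case (I), with $\delta\le6$. Then $m=7$.
\item $k\ge5$. Then $\delta\le8$ and $n\ge2^k-8$, so $m\ge2^{k-1}-5\ge k+4$.
\end{itemize}
In all three, $m\ge k+1$. Parts (1), (2) and (3) of Lemma \ref{lem:spin}, respectively, show that $2^{k+1}$ divides both terms on the left of \eqref{twok}. This is a contradiction, and part (1) of the theorem follows.

For part (2), only $n=2$, $r=1$ remains to be considered. The elements of a plane of rank one matrices have a common image or a common kernel. A common kernel would give $R(y)=0$ for some $y\neq0$. So $\A$ has Radon type. Sharpness is shown in Example \ref{ex:rank}.
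\end{proof}

\begin{proof}[Proof of Theorem \ref{th:total}]
If $\delta=0$, then $n\le\rho(n)$, so $n\in\{1,2,4,8\}$. Let $\delta\ge1$. No nonzero $\zeta$ annihilates all products, so $\A\diamond\A=\A$, and $\A$ does not have Radon type.

Identify $\A^*$ with $\A$ in any way. The product $(x,\zeta)\mapsto\zeta\circ L(x)$ then defines an algebra of constant rank whose kernel bundle is $F^*\cong F$. By Lemma \ref{lem:wE}, $w(F)\ne1$. So case (II) of Proposition \ref{pro:SW} holds for $\A$. The preceding proof shows that $(n,\delta)$ is then $(3,1)$, $(7,1)$ or $(6,2)$.
\end{proof}

\section{Quasicomposition algebras}\label{sec:qc}

\subsection{Statement and reformulation}
Let $\A$ be a quasicomposition algebra. For anisotropic $x$, the operator $L(x^\sigma)L(x)/q(x)$ is a self-adjoint projection with the same kernel as $L(x)$. The ranks of a projection and of its complement are both lower semicontinuous. Over the algebraic closure the anisotropic vectors form an irreducible variety. So $\delta=\dim\ker L(x)$ does not depend on the anisotropic vector $x$. This is the \emph{defect}, and $\delta<n=\dim\A$.

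\begin{theorem}\label{th:qc}
The dimension $n$ and defect $\delta$ of a quasicomposition algebra over a field $\F$ of characteristic not $2$ appear in Table \ref{tab}. If $\F$ is algebraically closed, or if $\F=\R$ and $h$ is positive definite, the algebra is isotopic to the algebra $D^\perp\subset C$ of Example \ref{ex:CD} with $\dim C=n+\delta$ and $\dim D=\delta$.
\end{theorem}

By extension of scalars it suffices to treat the two special cases. One of them is assumed from now on, so every anisotropic vector is a multiple of a unit vector.

Let $V_1,V_2,V_3$ be $n$-dimensional spaces with metrics, and let $t$ be a trilinear form on their product. Let $\{i,j,l\}=\{1,2,3\}$. For $x\in V_i$ and $y\in V_j$, define $xy=yx\in V_l$ by requiring that $h(xy,z)$ be the value of $t$ on the three vectors. Multiplication by $x$ is a self-adjoint operator $M(x)$ on $V_j\oplus V_l$ that interchanges the summands. A word such as $zxyv$ means $z(x(yv))$.

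\begin{definition}
The form $t$ is a \emph{quasicomposition form of type $(n,\delta)$} if
\begin{equation}\label{M3}
M(x)^3=q(x)M(x)
\end{equation}
for all $x$ in each $V_i$, and if for anisotropic $x$ the kernel of $M(x)$ on each summand has dimension $\delta$.
\end{definition}

These kernels are nondegenerate subspaces, and $t=0$ exactly when $\delta=n$. For the form \eqref{tdef}, the restriction of $M(x)$ to $V_2$ is $\sigma L(x)$ when $x\in V_1$. By \eqref{qc} and cyclic symmetry, \eqref{tdef} is a quasicomposition form of type $(n,\delta)$.

\subsection{Doubling the defect}
Let $t$ be a quasicomposition form with $0<\delta<n$.

\begin{lemma}\label{lem:K}
There are nondegenerate subspaces $K_i\subset V_i$ of dimension $\delta$ with $K_iK_j=0$ for $i\ne j$.
\end{lemma}

\begin{proof}
Let $x\in V_1$ be anisotropic, and let $y\in V_2$ and $z\in V_3$ satisfy $xy=xz=0$. Differentiate \eqref{M3} at $x$ in a direction $v$, and apply the result to $y$. This gives $xxvy=q(x)vy$. Pairing with $z$ gives $t(v,y,z)=0$ for all $v$, so $yz=0$. Thus the two kernels of an anisotropic vector in any $V_i$ annihilate each other.

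Let $K_2,K_3$ be the kernels of $x$. Choose anisotropic $y\in K_2$ and $z\in K_3$. By dimension, the kernel of $y$ in $V_3$ is $K_3$. Let $K_1$ be its kernel in $V_1$. Then $K_1K_3=0$. So the kernels of $z$ are $K_1$ and $K_2$, and $K_1K_2=0$.
\end{proof}

Put $U_i=K_i^\perp$. For $x\in K_i$, the operator $M(x)$ preserves $U_j\oplus U_l$, and its square there is $q(x)$. This holds for anisotropic $x$ by \eqref{M3}, and for all $x$ by density. Let $\tau$ be the restriction of $t$ to $U_1\times U_2\times U_3$.

\begin{proposition}\label{pro:double}
The form $\tau$ is a quasicomposition form of type $(n-\delta,2\delta)$. In particular $n\ge3\delta$. Moreover, for $x\in K_1$, $y\in K_2$, $z\in K_3$ and $v\in U_1$,
\begin{equation}\label{vanish}
vxyv=0=vxzv .
\end{equation}
\end{proposition}

\begin{proof}
Let $x\in K_1$ be a unit vector, and let $v\in U_1$. Decompose $V_2\oplus V_3=U\oplus K$, where $U=U_2\oplus U_3$ and $K=K_2\oplus K_3$. Then
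\[
M(x)=\begin{pmatrix}N&0\\0&0\end{pmatrix},\qquad M(v)=\begin{pmatrix}\ell&\kappa\\\kappa^*&0\end{pmatrix},\qquad N^2=1,\qquad\kappa^*\kappa=q(v).
\]
Here $\ell$ is multiplication by $v$ for the form $\tau$. The last identity holds because $q(yv)=q(y)q(v)$ for $y\in K_2$ and for $y\in K_3$.

Expand \eqref{M3} at $x+\epsilon v$. The $UU$ block of order $\epsilon$ gives
\begin{equation}\label{anti}
N\ell=-\ell N .
\end{equation}
Using this, the $KK$ and $UU$ blocks of order $\epsilon^2$ give
\begin{equation}\label{order2}
\kappa^*N\kappa=0,\qquad\ell^2=q(v)-\kappa\kappa^*-N\kappa\kappa^*N .
\end{equation}

The relation \eqref{anti} holds for each of the three indices. Let $y\in K_2$ be a unit vector and let $w\in U_2$. On $U_1\oplus U_3$, multiplication by $y$ and $\tau$-multiplication by $w$ are anticommuting self-adjoint operators. Their product is skew, so $\tau(v,w,yv)=0$. As $w$ is arbitrary, $\ell\kappa y=0$. Unit vectors span $K_2$, and the same argument applies to $K_3$. Hence $\ell\kappa=0$, and $\ell N\kappa=0$ by \eqref{anti}.

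Together with $\kappa^*N\kappa=0$, this says that $M(v)N\kappa=0$, which is \eqref{vanish} for unit $x$. The general case follows by linearity.

Multiplying the second identity of \eqref{order2} by $\ell$ gives $\ell^3=q(v)\ell$. For anisotropic $v$ it also shows that $\ker\ell=\kappa K\oplus N\kappa K$, an orthogonal sum. This kernel meets each of $U_2$ and $U_3$ in dimension $2\delta$. The other two indices are treated in the same way.
\end{proof}

\subsection{Commuting Clifford structures}
Fix unit vectors $x_0\in K_1$, $y_0\in K_2$, $z_0\in K_3$. For $x\in K_1$, $y\in K_2$, $z\in K_3$, define operators on $U_1$ by
\begin{equation}\label{ABC}
J=z_0x_0y_0,\qquad A_x=y_0x_0xy_0,\qquad B_y=y_0y,\qquad C_z=J^{-1}zx_0y_0 .
\end{equation}

\begin{lemma}\label{lem:cliff}
The operator $J$ is skew and $J^2=-1$. Let $x\perp x_0$, $y\perp y_0$, $z\perp z_0$. Then $A_x,B_y,C_z$ are skew, with squares $-q(x),-q(y),-q(z)$. They commute with one another and anticommute with $J$.
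\end{lemma}

\begin{proof}
For arbitrary $x,y,z$, the operator $zxy=JC_zA_xB_y$ is skew, because $h(zxyv,v)=h(vxyv,z)=0$ by \eqref{vanish}. In particular the isometry $J$ is skew, so $J^2=-1$.

Polarizing $A_x^*A_x=q(x)$, with $A_{x_0}=1$, shows that $A_x$ is skew for $x\perp x_0$. The same holds for $B_y$ and $C_z$. The skewness of $JA_x$, $JB_y$ and $JC_z$ gives the anticommutation. Next, $(JA_xB_y)^*=-JB_yA_x$, so the skewness of $JA_xB_y$ gives $A_xB_y=B_yA_x$. The other two pairs are treated in the same way.
\end{proof}

\begin{lemma}\label{lem:terminal}
If $n=3\delta$, then $\delta\le2$.
\end{lemma}

\begin{proof}
Extend scalars to the algebraic closure, and put $p=\lfloor(\delta-1)/2\rfloor$. Any $2p$ orthonormal vectors in $K_1\cap x_0^\perp$ give operators $A_x$ that generate a full matrix algebra of size $2^p$. The $B_y$ and the $C_z$ give two more such algebras, and the three commute. So $8^p$ divides $\dim U_1=2\delta\le4p+4$.

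If $\delta\ge3$, this forces $p=1$ and $\delta=4$, and the three algebras generate $\operatorname{End}U_1$. Let $x_1,x_2,x_3$ be an orthonormal basis of $K_1\cap x_0^\perp$. The invertible operator $A_{x_1}A_{x_2}A_{x_3}$ commutes with all the generators, so it is a scalar. But it anticommutes with $J$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:qc}}

\emph{The list of types.} Let $\delta\ge1$. Apply Proposition \ref{pro:double} repeatedly, as long as the restricted form is nonzero. Each step doubles $\delta$ and preserves $n+\delta$. The last nonzero form has type $(3\delta',\delta')$, and $\delta'\le2$ by Lemma \ref{lem:terminal}. So $(n,\delta)$ is $(3,1)$, $(6,2)$ or $(7,1)$.

\emph{Defect $0$.} Here $xxy=q(x)y$ and $q(xy)=q(x)q(y)$. Choose unit vectors $x_0\in V_1$ and $y_0\in V_2$. The product $b\cdot c=(y_0b)(x_0c)$ makes $V_3$ a Hurwitz algebra with unit $x_0y_0$. Since $xy=(y_0x)\cdot(x_0y)$, the algebra is isotopic to it. In particular $n\in\{1,2,4,8\}$.

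\emph{Defect $1$.} For $\alpha\in\F$ and $v\in U_1$, define isometries $\varphi:V_1\to V_2$ and $\psi:V_1\to V_3$ by
\[
\varphi(\alpha x_0+v)=\alpha y_0-x_0y_0v,\qquad\psi(\alpha x_0+v)=\alpha z_0-x_0z_0v .
\]
By \eqref{vanish}, $b\varphi(b)=0=b\psi(b)$ for all $b\in V_1$. So the form $h(b\times c,e):=t(b,\varphi c,\psi e)$ is alternating.

The skew operator $c\mapsto b\times c$ has cube equal to $-q(b)$ times itself. For anisotropic $b$ its kernel is $\F b$. Hence
\[
b\times(b\times c)=-q(b)c+h(b,c)b ,
\]
and by density this holds for all $b$. Therefore $\F1\oplus V_1$, with $bc=-h(b,c)1+b\times c$, is a Hurwitz algebra, and the given algebra is isotopic to $1^\perp$.

\emph{Defect $2$.} Here $n=6$ and $\dim U_i=4$, and $\tau=0$ by Proposition \ref{pro:double}. Complete $x_0,y_0,z_0$ to orthonormal bases of $K_1,K_2,K_3$ by vectors $x_1,y_1,z_1$. Let $A,B,C$ be the corresponding operators \eqref{ABC}.

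For any unit vector $v\in U_1$, the vectors $v,Jv,Av,JAv$ form an orthonormal basis, by Lemma \ref{lem:cliff}. The operator $AB$ is a self-adjoint involution commuting with $J$ and $A$. A nonzero eigenspace is nondegenerate, so it contains such a basis. Hence $AB=\pm1$, and likewise $AC=\pm1$. After changing the signs of $y_1$ and $z_1$ if necessary, $A=B=C$.

Transport the basis of $U_1$ to $U_3$ by $y_0$, and to $U_2$ by $x_0y_0$. By \eqref{ABC},
\[
y|_{U_1}=y_0B_y,\qquad x|_{U_3}=x_0y_0A_xy_0,\qquad z|_{U_2}=JC_zy_0x_0 .
\]
These formulas determine every coefficient of $t$ in the chosen orthonormal bases. So any two quasicomposition algebras of type $(6,2)$ are isotopic, and Example \ref{ex:CD} provides one. \qed

\section{Which Hsiang algebras are triples}\label{sec:triples}

The \emph{triple} of a Euclidean metrized algebra $\A$ is the commutative algebra on $\A^3$ whose cubic form is \eqref{tdef}. It is a normalized radial Hsiang algebra if and only if $\A$ is a quasicomposition algebra \cite[Section~6]{FT}. Isotopic algebras have isometrically isomorphic triples. Theorems \ref{th:qc} and \ref{th:total} therefore give the following.

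\begin{corollary}\label{cor:triples}
Exactly seven normalized radial Hsiang algebras are triples of Euclidean metrized algebras. Their cubic forms are:
\begin{enumerate}
\item $\re((z_1z_2)z_3)$ over $\R$, $\C$, $\mathbb H$, $\mathbb O$, in dimensions $3$, $6$, $12$, $24$;
\item the determinant of a real $3\times3$ matrix, in dimension $9$;
\item the real part of the determinant of a complex $3\times3$ matrix, in dimension $18$;
\item $\langle x\times y,z\rangle$ for $x,y,z\in\R^7$, in dimension $21$.
\end{enumerate}
In particular, the Hsiang algebras of dimensions $15$, $27$, $30$ and $54$ are not triples. There is no real metrized algebra of constant rank in dimension $5$, $9$, $10$ or $18$.
\end{corollary}

Thus the missing dimensions cannot be reached by any weakening of \eqref{qc} that keeps the metric and the constancy of the rank.

\section{Radial solutions of higher degree}\label{sec:degree}

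Write $\Delta_\infty u=\frac12\langle Du,D|Du|^2\rangle$. For harmonic $u$, equation \eqref{radial} is
\begin{equation}\label{inf}
\Delta_\infty u=\theta|x|^{2d-4}u .
\end{equation}
Harmonicity is not needed to analyze \eqref{inf}.

\begin{theorem}\label{th:degree}
Let $u$ be a real form of degree $d\ge4$ on $\R^n$ that solves \eqref{inf}, normalized so that $\max|u|=1$ on the unit sphere. Then $|Du|^2=d^2|x|^{2d-2}$.
\end{theorem}

At a maximum point of $|u|$ on the sphere, $Du=d\,u\,x$. Evaluating \eqref{inf} there gives $\theta=d^3(d-1)$. Along the gradient flow $\dot x=Du$, the derivatives of $|x|^2$, $u$ and $|Du|^2$ are $2du$, $|Du|^2$ and $2\theta|x|^{2d-4}u$. It follows that
\begin{equation}\label{integrals}
\cE=|Du|^2-d^2|x|^{2d-2},\qquad\Phi=u^2-\tfrac1d|x|^2\cE-|x|^{2d}
\end{equation}
are first integrals of the flow.

\begin{lemma}\label{lem:nosing}
The gradient $Du$ vanishes only at the origin.
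\end{lemma}

\begin{proof}
Suppose that $Du(x)=0$ with $|x|=1$. Then $u(x)=0$. If $u$ vanishes at $x$ to order $j\ge3$, then $\Delta_\infty u$ vanishes to order at least $3j-4>j$, contrary to \eqref{inf}. So $H=\hess u(x)\neq0$. The second order terms of \eqref{inf} at $x$ give $H^3=\frac12\theta H$. Since $Hx=0$, there is a unit eigenvector $y\perp x$ whose eigenvalue $\mu$ satisfies $\mu^2=\frac12d^3(d-1)$.

The even part of $\phi\mapsto u(x\cos\phi+y\sin\phi)$ equals $p(\cos\phi)$ for a polynomial $p$ of degree at most $d$. It satisfies $|p|\le1$ on $[-1,1]$, $p(\pm1)=0$ and $p'(1)=-\mu$. Schur's inequality \cite{Schur} states that such a polynomial has $|p'(1)|\le d\cot(\pi/2d)$.

For completeness, here is the argument. Let $T_d$ be the Chebyshev polynomial and put $g(\eta)=T_d(\eta\cos\frac\pi{2d})$. Then $g(\pm1)=0$ and $g'(1)=d\cot(\pi/2d)$, and $g$ takes the values $\pm1$ alternately at $d-1$ interior points. If $|p'(1)|>g'(1)$, choose $c$ with $|c|<1$ and $cp'(1)=g'(1)$. Then $g-cp$ is nonzero, yet it has a double zero at $1$, a zero at $-1$ and $d-2$ interior zeros. This is impossible.

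Therefore
\begin{equation}\label{cot}
\tfrac12d(d-1)\le\cot^2\frac{\pi}{2d}.
\end{equation}
For $d=4$ and $d=5$ the right side is $3+2\sqrt2<6$ and $5+2\sqrt5<10$. For $d\ge6$ it is less than $4d^2/\pi^2<\frac12d(d-1)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:degree}]
Suppose that $\cE\not\equiv0$, and let $e$ maximize $|\cE|$ on the unit sphere. Then $D\cE(e)=(2d-2)\cE(e)e$. From $\langle Du,D\cE\rangle=0$ it follows that $u(e)=0$. By Lemma \ref{lem:nosing}, $e$ and $Du(e)$ span a plane $\Pi$.

By \eqref{integrals}, $D\Phi(e)=-2(\cE(e)+d)e$. So the first integral $\Phi-c\cE$ has a critical point at $e$ for
\[
c=-\frac{\cE(e)+d}{(d-1)\cE(e)}.\qquad\text{Moreover}\qquad\frac1d+c=-\frac{|Du(e)|^2}{d(d-1)\cE(e)}\ne0 .
\]
The critical set of a first integral is invariant under the flow. Hence, along the trajectory through $e$,
\[
\Bigl(\frac{|x|^2}d+c\Bigr)D\cE=2u\,Du-\Bigl(\frac2d\cE+2d|x|^{2d-2}\Bigr)x .
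\]
Near $e$, this expresses $\ddot x=\frac12D|Du|^2$ as a linear combination of $x$ and $\dot x$ with smooth coefficients. So the trajectory stays in $\Pi$. By homogeneity, $Du$ is tangent to $\Pi$ on an open subset of $\Pi$, and hence on all of $\Pi$.

The binary forms $\cE|_\Pi\neq0$ and $\Phi|_\Pi$ are thus first integrals of one nonzero planar vector field. Their differentials are proportional. By Euler's identity, $\Phi^{d-1}=c'\cE^d$ on $\Pi$ for a constant $c'$.

If $c'=0$, then $\Phi=0$ on $\Pi$. On the unit circle this reads $(u')^2=d(d-1)(1-u^2)$. As $u$ is not constant there, $u''=-d(d-1)u$. No nonzero trigonometric polynomial solves this equation, because $d(d-1)$ is not a square.

If $c'\ne0$, unique factorization shows that $\cE|_\Pi$ is a multiple of $P^{d-1}$ for a real quadratic form $P$. Then $P$ is a first integral. Write $P=\alpha\eta_1^2+\beta\eta_2^2$ in orthonormal coordinates on $\Pi$. Every monomial $\eta_1^i\eta_2^{d-i}$ of $u|_\Pi$ satisfies $\alpha i+\beta(d-i)=0$, so $u|_\Pi$ is a single monomial. Since $d\ge4$, it has a critical point other than the origin. As $Du$ is tangent to $\Pi$, this contradicts Lemma \ref{lem:nosing}.
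\end{proof}

For $n\geq3$, a harmonic form of degree $d$ with $|Du|^2=d^2|x|^{2d-2}$ is the Cartan--M\"unzner polynomial of an isoparametric family. The family has $d$ distinct principal curvatures, all of multiplicity $(n-2)/d$, and $d\in\{1,2,3,4,6\}$ \cite{Munzner}. For $d=4$ and $d=6$ the common multiplicity is $1$ or $2$, and all four cases occur \cite{Abresch,CR}. Conversely, such a polynomial solves \eqref{inf}.

\begin{corollary}\label{cor:degree}
Let $d\ge4$ and $n\ge3$. The nonzero harmonic forms solving \eqref{radial} are exactly the nonzero multiples of the Cartan--M\"unzner polynomials of degree $d$ with equal multiplicities. They exist exactly when $(d,n)$ is $(4,6)$, $(4,10)$, $(6,8)$ or $(6,14)$.
\end{corollary}

\section{Concluding remarks}

The inequality \eqref{cot} is an equality for $d=2$ and $d=3$. So degree three is the last in which a harmonic solution of \eqref{radial} can have a singular link. The singular cubics of Corollary \ref{cor:triples} are extremal for Schur's inequality at each singular point.

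Corollary \ref{cor:degree} assumes harmonicity. For cubics this assumption excludes only the cube of a linear form \cite[Ch.~6]{NTV}. The corresponding statement in higher degree is not proved here.

Theorem \ref{th:qc} is a classification up to isotopy, which is the equivalence that matters for the associated cones. An isotopy class can contain several isomorphism classes, such as the complex and paracomplex numbers. These are not enumerated here, and characteristic $2$ is not treated.

\end{document}
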